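\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\TE}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\pv}{\operatorname{pv}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

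\begin{document}

\title[Spiral singularities for the Peskin problem]{Finite time spiral singularities for the Hookean and the fully nonlinear Peskin problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Peskin problem describes a closed elastic string that moves with the two-dimensional Stokes flow generated by its own tension. We prove that smooth embedded strings can become singular in finite time, with no external force. This holds for Hooke's law, and for every smooth tension law with $\TE(0)=0$ and $\TE'>0$. At the singular time the curvature blows up, the arc-chord condition fails at one material point, and the string winds infinitely often around that point as a double logarithmic spiral. The scaling critical Besov norm of the parametrization stays bounded. The singularities are modeled on an infinite sequence of exact rotating self-similar solutions. We construct these, without computer assistance, by using the similarity exponent as a large parameter.
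\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The Peskin problem is the basic model behind the immersed boundary method for fluid-structure interaction \cite{Peskin}. A closed elastic string $X(t,\theta)$, with material coordinate $\theta\in\T=\R/2\pi\mathbb Z$, lies in a planar Stokes fluid of viscosity one. Writing $X'=\partial_\theta X$, the equations are
\begin{equation*}
\begin{gathered}
-\Delta u+\nabla p=\int_\T\partial_\theta\Big(\TE(|X'|)\frac{X'}{|X'|}\Big)\delta(x-X(t,\theta))\,d\theta,\\
\nabla\cdot u=0,\qquad \partial_tX=u(t,X).
\end{gathered}
\end{equation*}
Here $\TE$ is the tension law, and Hooke's law is $\TE(r)=r$. We identify $\R^2$ with $\C$. From now on $\Delta X$ denotes the difference $X(\eta)-X(\theta)$. Eliminating the fluid gives the boundary integral equation $\partial_tX=\cU_\TE[X]$, where
\begin{equation}\label{peskin}
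\cU_\TE[X](\theta)=\frac1{4\pi}\pv\int\frac{\TE(|X'(\eta)|)}{|X'(\eta)|}\,\Re\Big(\frac{X'(\eta)^2}{(\Delta X)^2}\Big)\Delta X\,d\eta .
\end{equation}
This is the formulation of Cameron and Strain \cite[\S2]{CS} in the complex notation of Tong and Wei \cite{TW}. For Hooke's law we write $\cU$ in place of $\cU_\TE$. A string is embedded and non-degenerate when its arc-chord number
\[
|X|_*=\inf_{\eta\ne\theta}\frac{|X(\eta)-X(\theta)|}{|\eta-\theta|}
\]
is positive.

The local theory is well developed. For Hooke's law, Lin and Tong \cite{LT} and Mori, Rodenberg and Spirn \cite{MRS} proved local well-posedness in subcritical spaces, together with the stability of circles. Critical spaces were reached in \cite{GMS,CN}. For general tension laws, Cameron and Strain \cite{CS} proved local well-posedness and smoothing for arbitrary data in the critical space $\dot B^{3/2}_{2,1}$ with positive arc-chord number. Data with small corners are treated in \cite{GH,CHN}. For three dimensions and for fluids with inertia see \cite{GHKMZ,TW2}.

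Much less is known about large solutions. Tong \cite{Tong} constructed global solutions for a straight string. Tong and Wei \cite{TW} proved global existence for Hookean strings that initially satisfy $|\arg(X'(\theta)X'(\eta)/(\Delta X)^2)|<\pi/4$. It is shown in \cite{MRS} that a Hookean solution can only cease to exist if $\|X'\|_{C^\gamma}/|X|_*$ becomes infinite. These works leave open whether that ever happens. In this paper we prove that it does. Thus the local solutions of \cite{LT,MRS,CS} are in general not global.

\subsection{Scaling}
The Hookean equation is invariant under $X\mapsto cX(\lambda t,\lambda\theta)$ for $c\in\C\setminus\{0\}$ and $\lambda>0$. We put the singular time at $t=0$, and for $a=A+iB\in\C$ we look for a solution on the line of the form
\begin{equation}\label{ansatz}
X_*(t,\theta)=|t|^aY(\theta/|t|),\qquad t<0,\quad\theta\in\R .
\end{equation}
The profile has to solve
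\begin{equation}\label{profile}
\xi Y'(\xi)-aY(\xi)=\cU[Y](\xi).
\end{equation}
The integral now runs over $\R$, with a symmetric principal value at infinity. Scaling does not determine $a$. Its imaginary part is a rate of rotation.

\subsection{Notation}
We write $f\lesssim g$ if $f\le Cg$, and $f\approx g$ if $f\lesssim g\lesssim f$. On $\R$ and on $\T$ we use
\[
\Lambda f(\theta)=(-\partial_\theta^2)^{1/2}f(\theta)=-\frac1\pi\pv\int_\R\frac{f(\eta)-f(\theta)}{(\eta-\theta)^2}\,d\eta .
\]
We set $C^{-1/4}=B^{-1/4}_{\infty,\infty}(\T)$. For $\theta\in\T$, $|\theta|$ is the distance to $0$.

\subsection{Main results}
We assume that
\begin{equation}\label{tension}
\TE\in C^\infty([0,\infty)),\qquad\TE(0)=0,\qquad\TE'>0\ \text{ on }[0,\infty),
\end{equation}
and we rescale time so that $\TE'(0)=1$.

\begin{theorem}[Finite time singularity]\label{thm:main}
Let $\TE$ satisfy \eqref{tension}, for instance $\TE(r)=r$. Then there are $T>0$ and a solution $X\in C^\infty([-T,0)\times\T)$ of the Peskin problem, with $|X(t)|_*>0$ for $t<0$, that becomes singular at $t=0$.

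More precisely, let $(a,Y,c)$ be any of the triples in Theorem \ref{thm:profile}. Then $X$ can be chosen so that the following hold for some $\kappa>0$ and $\lambda_0\in\C\setminus\{0\}$.
\begin{enumerate}
\item For $|\theta|\le1$,
\[
X'(t,\theta)=\lambda_0|t|^{a-1}Y'(\theta/|t|)\big(1+O((|t|+|\theta|)^\kappa)\big).
\]
\item We have $|X(t)|_*\approx|t|^{A-1}$, and the maximal curvature is $\gtrsim|t|^{-A}$. However, $X(t)$ stays bounded in $C^{1,3/4}(\T)$, and hence in $\dot B^{3/2}_{2,1}$.
\item As $t\to0$, $X(t)$ converges in $C^1$ to an injective map $X(0)$, and
\[
X(0,\theta)-X(0,0)=c\lambda_0\operatorname{sgn}(\theta)\,|\theta|^Ae^{iB\log|\theta|}\big(1+O(|\theta|^\kappa)\big).
\]
Since $B\neq0$, the final curve winds infinitely often around $X(0,0)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Self-similar profiles]\label{thm:profile}
For every sufficiently large even integer $n$ there is $a=A+iB$ with
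\[
|2A-2-n|\le\log n,\qquad 0<B\le2^{-n/5},
\]
such that \eqref{profile} has an odd, real analytic, injective solution $Y:\R\to\C$ with $Y'\ne0$. It extends holomorphically to a sector around the positive real axis. In this sector $Y(\xi)=c\,\xi^a(1+O(|\xi|^{-1}))$ as $|\xi|\to\infty$, with $c\neq0$.
\end{theorem}

\begin{remark}
By (2), the existence time in \cite{CS} cannot be made independent of the arc-chord number, and no continuation criterion can be based on the critical norm alone. We do not claim that the singularities are stable. The initial data are tuned in finitely many directions.
\end{remark}

\subsection{Discussion of the assumptions on the tension}
At the singular point $|X'|$ tends to zero, so only the behavior of $\TE$ near $r=0$ matters. This is why one Hookean profile serves for all the laws in \eqref{tension}, such as $\arctan r$ or $r+r^3$. The theorem says nothing about laws with $\TE(0+)>0$, or about $\TE(r)=r^p$ with $p\ne1$.

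\subsection{Overview of the proof}
The profile consists of a horizontal \emph{core} under weak tension and two long, nearly vertical \emph{arms}. One arm goes up from the right end of the core, and the other goes down from the left end. Suppose the arms are $\pm iy(\xi)$. Their parts beyond $\xi$ produce, at smaller scales, the straining flow $(-Sx_1,Sx_2)$ with
\[
S(\xi)=\frac1{2\pi}\int_\xi^\infty(y'/y)^2 .
\]
When $A$ is large, about $A$ dyadic scales contribute to $S$, and this flow dominates all local interactions. Then \eqref{profile} becomes $\xi y'=(A+S)y$, which is solved by $y=(\xi-A/2\pi)^A$. At $\xi=A/\pi$ we have $S=A$, which to leading order is the compression needed to shrink the core self-similarly. We attach the arms there. So the arms squeeze the core, and at the same time they peel material off its ends.

In the core the vertical displacement behaves like $\xi^{2A-1}$. Smoothness at $\xi=0$ therefore restricts $2A-1$ to a discrete set. To resolve this resonance of high order we work with holomorphic functions on the union of a disc and a thin neighborhood of the real axis. A shift of the contour removes all singular integrals, and the profile is obtained from the Schauder--Tychonoff theorem. Incompressibility then gives an almost conserved Wronskian, which forces $B>0$. Finally, the linearized evolution has only finitely many unstable directions, and this allows us to close the string and to change the tension law.

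Several of these ideas come from other problems. The reduction of a nonlocal velocity to a strain accumulated over many scales is due to Kiselev and \v Sver\'ak \cite{KS}, and Elgindi \cite{Elgindi} made it the leading term of a blow-up construction by means of a small parameter. The selection of similarity exponents by smoothness near a high order resonance appears in \cite{MRRS}. Continuation in the material variable is classical for vortex sheets \cite{CO}, and profiles were built by a Schauder argument in \cite{HQWW}. Truncating a profile at the cost of finitely many conditions follows the scheme of \cite{CRS,MRRS,EP}. Finite time spirals are known for a time reversible dispersive flow of curves \cite{DK}.

\subsection{Outline}
In \S\ref{sec:class} we introduce a convex set of candidate profiles. In \S\ref{sec:arc} we prove a complex arc-chord condition for them and continue the velocity to the complex domain. The velocity is estimated in \S\ref{sec:est}. Theorem \ref{thm:profile} is proved in \S\ref{sec:fix} and \S\ref{sec:B}. The linearized problem is studied in \S\ref{sec:lin}, and Theorem \ref{thm:main} is proved in \S\ref{sec:proof}.

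\section{The class of admissible profiles}\label{sec:class}

In \S\ref{sec:class}--\S\ref{sec:B}, $n$ is a large even integer. Implicit constants are absolute, and $o(1)$ refers to $n\to\infty$, uniformly over the set $\cK$ defined below. Put
\[
\eps=n^{-1/10},\qquad\delta=\eps^6,\qquad R=(\delta/n)^{1/n}=1-O(n^{-1}\log n).
\]
We work in the star-shaped domain $\cD=D\cup\cS$, where
\[
D=\{|\zeta|<R\},\qquad\cS=\Big\{|\Im\zeta|<\frac{1.4}n\max\Big(1,\frac{|\Re\zeta|}2\Big)\Big\}.
\]
The contour $\cC\subset\cS$ is $\Im\sigma=-\frac{1.3}n\max(1,|\Re\sigma|/2)$, oriented from left to right. We call a function \emph{symmetric} if $f(-\zeta)=f(\zeta)=\overline{f(\bar\zeta)}$.

Let $\tau=\tau(\zeta)=n\log|\zeta|$, so that $\partial_\tau=n^{-1}\zeta\partial_\zeta$ along rays. We use the real functions
\[
\zeta_*=\max(1,|\zeta|),\qquad\varsigma=\frac1{2\zeta_*-1},\qquad r=\frac{1+\varsigma}2,\qquad w=\Big(2-\frac1{\zeta_*}\Big)^{-n/4},
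\]
and the symmetric holomorphic functions
\[
P_0=n\zeta^n,\qquad\chi=\frac{P_0^2}{1+P_0^2},\qquad S_0=\frac{n}{2\big(2(1+\zeta^n)^{1/n}-1\big)} .
\]
These are well defined because $|P_0|\le\delta$ in $D$ and $|\arg\zeta^n|\le1.41<\pi/2$ in $\cD\setminus D$. We have
\begin{equation}\label{basic}
\begin{gathered}
S_0=\tfrac n2\varsigma\,(1+O(n^{-1})),\qquad|1+P_0^2|\approx1+|P_0|^2,\\
\partial_\tau\log w=-\varsigma/4\quad\text{for }\tau>0 .
\end{gathered}
\end{equation}

\begin{definition}\label{def:K}
Let $\cK$ be the set of $(g,P,I,\nu)$, where $\nu\in[-\log n,\log n]$ and $g,P,I$ are symmetric holomorphic functions on $\cD$ with $g(0)=I(0)=0$, such that
\begin{gather}
|\zeta g'-n(r-1)|\le n\eps\ \text{ in }\cD,\qquad|g|\le2\ \text{ and }\ |\Im g|\le1.1\ \text{ in }D,\label{Kg}\\
|I|\le w/\eps\ \text{ and }\ |\zeta I'|\le|S_0\chi|\,w/\eps\ \text{ in }\cD,\label{KI}\\
\begin{gathered}
|\zeta P'-nP|\le\eps^{-2}\ \text{ in }\cD,\\
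|P|\le\delta\log n\ \text{ in }D,\qquad|P/P_0-1|\le\eps\ \text{ in }\cD\setminus D .
\end{gathered}\label{KP}
\end{gather}
\end{definition}

The set $\cK$ is convex, and it is compact for locally uniform convergence by Montel's theorem. It contains the element with $\zeta g'=S_0-n/2$, $P=P_0$, $I=0$ and $\nu=0$.

To an element of $\cK$ we attach the numbers
\[
A=1+\frac{n+\nu}2,\qquad B=\lim_{\zeta\to+\infty}I(\zeta),\qquad\text{so that }|B|\le2^{-n/5}.
\]
We define $\varphi$ by $\varphi'=-I'/(2S_0)$ and $\varphi(0)=0$, and we set
\[
\psi=\arctan P,\qquad\alpha=\varphi+\psi,\qquad\rho=g+\tfrac12\log(1+P^2).
\]
The candidate profile $Z$ and its conjugate $W(\zeta)=\overline{Z(\bar\zeta)}$ are the odd functions with
\[
Z'=e^{\rho+i\alpha}=e^{g+i\varphi}(1+iP),\qquad W'=e^{\rho-i\alpha}=e^{g-i\varphi}(1-iP).
\]
Thus $\psi$ describes the turn from the core into the arms, and $\varphi$ describes the slow bending of the arms. We also put
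\[
y=\frac{\zeta_*|Z'|}n,\qquad x(\zeta)=\int_0^\zeta e^g,\qquad x_1=x(R)\approx1,\qquad v=e^{g(R)}\zeta^n .
\]

\begin{lemma}\label{lem:basic}
The following hold for every element of $\cK$.

(a) In $\cD$ we have $|Z'|\approx|W'|$, $|e^{\pm2i\psi}|\lesssim1$ and $|\rho'|+|\alpha'|\lesssim n/\zeta_*$. For $|\zeta|\le1$ we have $y\approx n^{-1}+|\zeta|^n$, and for $|\zeta|\le3$ we have $\varphi=o(1)$. In $D$ we have $|\varphi|\lesssim\delta^2/(n\eps)$ and $|\rho'|\lesssim n\eps$.

(b) If $\Re\zeta>0$ and $|\tau|$ is bounded, then
\[
Z=x_1+iv+o(1),\quad W=x_1-iv+o(1),\quad Z'=inv+o(n),\quad W'=-inv+o(n).
\]

(c) If $\Re\zeta>0$ and $|\zeta|\ge1$, then $|\partial_\tau\log(\zeta Z')-r|\le1.01\eps$ and $|Z|\approx|W|\approx y$. Moreover
\begin{gather}
\Big|\frac{\zeta Z'}{nZ}-r\Big|\le1.02\,\eps+Cw,\label{growth}\\
\frac WZ=-e^{-2i\varphi}(1+O(w)),\qquad\frac{W'}{Z'}=-e^{-2i\varphi}(1+O(w)).\label{straight}
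\end{gather}

(d) Let $\zeta\in\overline\cD$ and $\phi=\varphi(\sigma)-\varphi(\zeta)$. Then
\begin{gather}
\int_{\zeta_*}^\infty\Big(w(\sigma)(1+|\phi|)+|\phi|^2+\frac{\eps|\phi|}{\log n}\Big)\frac{n\,d\sigma}{\sigma^2}\lesssim w(\zeta),\label{phi1}\\
\int_{\zeta_*}^\infty\frac{2n\phi}{(2\sigma-1)^2}\,d\sigma=I(\zeta)-B+O(w(\zeta)).\label{phi2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{KI} we have $|\partial_\tau\varphi|\le|\chi|w/(n\eps)$. Outside $D$ we have $|\arg P|\le1.42$, so $|1\pm iP|\approx1+|P|$ in $\cD$. Between $|\zeta|=R$ and any bounded value of $\tau$, the function $g$ varies by $O(\eps\log n)$. These facts give (a), (b) and the first bound in (c). Near $\zeta=0$ the derivatives are bounded by the maximum principle.

For (c), note that $y$ grows in $\tau$ at a rate at least $\frac12-o(1)$, and $yw$ at a rate at least $\frac15$. Put $\Xi=\zeta Z'/n=\partial_\tau Z$ and integrate the equation for $\partial_\tau\Xi$ along a ray. Since $|\partial_\tau r|\le1/n$, we get
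\[
|\Xi-rZ|\le1.01\eps\int_0^\tau y\,d\tau'+\frac{Cy}n+C,\qquad\int_0^\tau y\,d\tau'\le(1+O(\eps))\frac yr .
\]
Together with (b) and $1/y\lesssim w$, this gives $|Z|\approx y$ and \eqref{growth}. The bound for $|W|$ follows by conjugation. The second formula in \eqref{straight} holds because $1/|P|\lesssim w$. Integrating it, we find
\[
|W+e^{-2i\varphi}Z|\lesssim1+\int_0^\tau(1+\tau-\tau')(yw)(\tau')\,d\tau'\lesssim yw,
\]
which is the first formula.

For (d) we may assume $\Re\zeta\ge0$. For real $\sigma>1$ we have $-w'\approx nw/\sigma^2$, and for $\sigma\ge\zeta_*$
\[
|\phi|\lesssim\frac{w(\zeta)\log n}{n\eps}+\frac1\eps\int_{\zeta_*}^\sigma w(\sigma')\frac{d\sigma'}{\sigma'} .
\]
This and Fubini's theorem bound the terms $w(\sigma)$ and $\eps|\phi|/\log n$ in \eqref{phi1}. For $\log\sigma\le\sqrt n$ we have $|\phi|\le\eps^2$, so there the other two terms are smaller. For $\log\sigma>\sqrt n$ they are negligible, since $|\phi|\lesssim w(\zeta)\eps^{-1}\log\sigma$. Finally \eqref{phi2} follows from an integration by parts, \eqref{basic} and $I(\zeta)-B=2\int_\zeta^\infty S_0\varphi'$.
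\end{proof}

\section{Control of the arc-chord condition}\label{sec:arc}

We write $\Delta Z=Z(\sigma)-Z(\zeta)$, and similarly for $W$.

\begin{lemma}\label{lem:arc}
The functions $Z$ and $W$ are injective on $\overline\cS$. Moreover
\[
|\Delta Z|\approx|\Delta W|\approx d:=|\sigma-\zeta|+y(\sigma)+y(\zeta)
\]
in each of the following cases:
\begin{enumerate}
\item $\zeta,\sigma\in\overline\cS$ and $|\sigma-\zeta|\ge\zeta_*/(2n)$;
\item $\zeta\in\overline D$, $\Im\zeta\ge0$ and $\sigma\in\cC$.
\end{enumerate}
In particular this holds for all $\sigma\in\cC$ and all $\zeta\in\overline\cD$ with $\Im\zeta\ge0$.
\end{lemma}

\begin{proof}
If $n|\log(\sigma_*/\zeta_*)|$ exceeds a large absolute constant, then by Lemma \ref{lem:basic} one of $|Z(\sigma)|$, $|Z(\zeta)|$ is comparable to $d$ and at least twice the other. The same holds for $W$. So assume that $n|\log(\sigma_*/\zeta_*)|\lesssim1$.

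Suppose that the argument of $dZ$ stays in an interval of length $\pi-0.1$ along a path from $\zeta$ to $\sigma$. Then $|\Delta Z|\approx\int|dZ|$. The paths below consist of one or two segments, and for them $\int|dZ|\approx d$ when $|\sigma-\zeta|\gtrsim\zeta_*/n$. Indeed, $|Z'|\gtrsim1$, $|Z'|$ is essentially constant on the scale $\zeta_*/n$, and it grows exponentially in $\tau$ where it is large.

Let both points be in $\overline\cS$. By conjugation it suffices to treat $Z$. In the rectangle $\overline\cS\cap\{|\Re\zeta|\le2\}$ we have
\[
-o(1)\le\arg Z'\le\pi/2+1.42+o(1).
\]
For $|\zeta|\le1$ this holds because $\Im g=O(\eps)$. For $|\zeta|\ge1$ it holds because $\arg Z'=\pi/2+r\arg\zeta^n+o(1)$. So in the rectangle we can use the straight segment.

If one point is outside the rectangle, then both have modulus at least $3/2$. On the part of $\overline\cS\cap\{\Re\zeta>0\}$ between their moduli, $\arg Z'$ and $\arg Z$ vary by at most $2$, by Lemma \ref{lem:basic}(c). If the points are on the same side of the origin, we use the shortest path in $\overline\cS$, whose direction is constant up to $o(1)$. If they are on opposite sides, then the angle between $Z(\sigma)$ and $-Z(\zeta)=Z(-\zeta)$ is at most $2$. This proves injectivity and case (1).

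In case (2) the reflection $\zeta\mapsto-\bar\zeta$ exchanges the roles of $Z$ and $W$, so we may assume $\Re\sigma\ge\Re\zeta$. Go vertically down from $\zeta$ to $\cC$, and then to the right along $\cC$. The following bounds hold up to $o(1)$. On the vertical part, \eqref{Kg} shows that $\arg dZ$ and $\arg dW$ lie in $[-\frac\pi2-1.1,-\frac\pi2+1.1]$. On the horizontal part $\Im g=o(1)$, and either $P=o(1)$ or $\arg P=-1.3+o(1)$. Hence there
\[
\arg dZ\in[0,\tfrac\pi2-1.3],\qquad\arg dW\in[-\tfrac\pi2-1.3,0].
\]
The total ranges have lengths at most $\pi-0.2$ and $\frac\pi2+1.3$.
\end{proof}

We now continue the velocity to $\cD$. For $b>0$ put $Y(\xi)=Z(2\pi b\,\xi/n)$. Then \eqref{profile} becomes $\zeta Z'-aZ=U$, where for real $\zeta$
\begin{equation}\label{U}
U(\zeta)=\frac b{4n}\pv\int_\R\Big(\frac{Z'(\sigma)^2}{\Delta Z}+\frac{W'(\sigma)^2\Delta Z}{(\Delta W)^2}\Big)d\sigma .
\end{equation}
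The principal value at infinity exists because $Z$ is odd and $|Z'/Z|\lesssim n/|\sigma|$. Write $U'/Z'=\Sigma+i\Omega$ on $\R$, with $\Sigma$ and $\Omega$ real. Since $Z$ and $U$ are odd, the profile equation is equivalent to
\begin{equation}\label{system}
\zeta\rho'=A-1+\Sigma,\qquad\zeta\alpha'=B+\Omega .
\end{equation}

By Lemma \ref{lem:arc}, the only pole in $\cS$ of the integrand in \eqref{U} is $\sigma=\zeta$, and the residue is $2Z'(\zeta)$. We move the contour below the pole, differentiate in $\zeta$, and then move the contour to $\cC$. With $\gamma=\pi b/(2n)$ this gives
\[
U'=m_0Z'+m_1W'-i\gamma Z'',\qquad\overline U{}'=-m_0W'+m_2Z'-i\gamma W''\qquad\text{on }\R,
\]
where
\begin{gather*}
m_0=\frac b{4n}\int_\cC\Big(\frac{Z'(\sigma)^2}{(\Delta Z)^2}-\frac{W'(\sigma)^2}{(\Delta W)^2}\Big)d\sigma,\\
m_1=\frac b{2n}\int_\cC\frac{W'(\sigma)^2\Delta Z}{(\Delta W)^3}\,d\sigma,\qquad m_2=\frac b{2n}\int_\cC\frac{Z'(\sigma)^2\Delta W}{(\Delta Z)^3}\,d\sigma .
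\end{gather*}
Therefore
\begin{equation}\label{SO}
\begin{aligned}
\Sigma&=\tfrac12\big(m_1e^{-2i\alpha}+m_2e^{2i\alpha}\big)-i\gamma\rho',\\
\Omega&=-im_0+\tfrac1{2i}\big(m_1e^{-2i\alpha}-m_2e^{2i\alpha}\big)-i\gamma\alpha'.
\end{aligned}
\end{equation}
By Lemma \ref{lem:arc} the $m_j$ are holomorphic in the upper half of $\cD$ and continuous on its closure. By Schwarz reflection, $\Sigma$ and $\Omega$ extend to symmetric holomorphic functions on $\cD$. It suffices to estimate them in the first quadrant.

\section{Main estimate}\label{sec:est}

Let $\ell(\zeta)=1+\log^+\big(1/(n^{-1}+|1-\zeta^2|)\big)$, so that $\ell\lesssim\log n$. Suppose that $b=1+O(\eps)$. By \eqref{growth},
\begin{equation}\label{density}
\frac bn\Big|\frac{Z'}Z\Big|^2=\frac n{(2\sigma-1)^2}\big(1+O(\eps+w)\big)\qquad\text{for real }\sigma\ge1 .
\end{equation}
The strain produced by the arms is
\[
S(\zeta)=\frac bn\int_{\zeta_*}^\infty\Big|\frac{Z'}Z\Big|^2d\sigma,\qquad\text{and}\qquad S(1)=\frac n2(1+O(\eps)).
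\]

\begin{lemma}\label{lem:m}
Let $b=1+O(\eps)$, and let $\zeta\in\overline\cD$ lie in the closed first quadrant. Then $|m_j|\lesssim n/\zeta_*$, and
\[
m_0=O(\ell),\qquad m_1e^{-2i\varphi}=-S-iJ+O(\ell),\qquad m_2e^{2i\varphi}=-S+iJ+O(\ell),
\]
where $J=I-B+O(\log n)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:arc} all the integrands are bounded by a constant times
\begin{equation}\label{majorant}
\frac{y(\sigma)^2}{d^2}\,\frac{n|d\sigma|}{\sigma_*^2}.
\end{equation}
Consider the part $|\sigma|\le\zeta_*$. If $|\zeta|\ge1$ it contributes $O(1/\zeta_*)$, since $d\ge y(\zeta)$ and $y$ grows exponentially. If $|\zeta|\le1$ we use $y^2\lesssim n^{-2}+e^{2\tau}$. The first term gives $n^{-1}\int|\sigma-\zeta|^{-2}|d\sigma|\lesssim1$. The second gives $\int_{\tau\le0}e^{2\tau}d^{-2}\,n|d\sigma|$, which is $O(\log n)$ because $d\gtrsim n^{-1}+e^\tau$. When $|1-\zeta^2|\ge n^{-1/2}$ we also have $d\gtrsim|1-\zeta^2|$ for $\tau\ge-\log n$. So this part is $O(\ell)$ in all cases.

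The part $|\sigma|\ge\zeta_*$ is $O(n/\zeta_*)$. In it we replace $\Delta Z$ and $\Delta W$ by $Z(\sigma)$ and $W(\sigma)$. The relative error is $O((1+y(\zeta))/y(\sigma))$, so the total error is $O(1)$. Moving the two remaining half-contours to the real axis also costs $O(1)$. The new integrands are even. By \eqref{straight} and \eqref{phi1} we obtain $m_0=O(\ell)$ and
\[
m_1e^{-2i\varphi(\zeta)}=-\frac bn\int_{\zeta_*}^\infty\Big|\frac{Z'}Z\Big|^2e^{2i\phi}\,d\sigma+O(\ell).
\]
The same formula holds for $m_2e^{2i\varphi(\zeta)}$ with $-\phi$ in place of $\phi$. Now expand $e^{\pm2i\phi}=1\pm2i\phi+O(|\phi|^2)$ and use \eqref{density}, \eqref{phi1} and \eqref{phi2}.
\end{proof}

At $\zeta=0$ we have $\rho'=\varphi=I=0$ and $n\psi^2=o(1)$. Hence $\Sigma(0)=-S(1)+O(1)$. Since $\Sigma$ is proportional to $b$, there is a unique $b$ with
\begin{equation}\label{bdef}
\Sigma(0)=1-A .
\end{equation}
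We fix this value from now on. It satisfies $b=1+O(\eps)$, and
\begin{equation}\label{S1}
2S(1)=n+\nu+O(1).
\end{equation}
Define the symmetric holomorphic functions
\[
G=B+\Omega-\frac n2\sin2\psi,\qquad H=\frac{1+P^2}{1+P_0^2}\,G .
\]

\begin{proposition}\label{prop:global}
In $\cD$ we have $|\Sigma|+|\Omega|\lesssim n/\zeta_*$, and
\begin{equation}\label{mainest}
\Sigma=-S\cos2\psi+O(1/\eps),\qquad G=-I\cos2\psi+O(w\log n).
\end{equation}
In particular $|H|\lesssim1/\eps$.
\end{proposition}

\begin{proof}
Everything follows from \eqref{SO}, Lemma \ref{lem:m} and \eqref{S1}, except for the bound on $G$ when $|\zeta|\ge1$. There we need a cancellation. Put
\[
p_\sigma=\frac{W'(\sigma)}{Z'(\sigma)},\qquad p_\zeta=\frac{W'(\zeta)}{Z'(\zeta)},\qquad q=\frac{\Delta W}{\Delta Z}.
\]
The second formula in \eqref{SO} factors as
\[
\Omega+i\gamma\alpha'=\frac b{4in}\int_\cC\frac{Z'(\sigma)^2}{(\Delta Z)^2}\Big(1-\frac q{p_\zeta}\Big)\Big(1+\frac{p_\sigma^2p_\zeta}{q^3}\Big)d\sigma .
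\]
For $|\sigma|\le|\zeta|$, \eqref{straight} and the exponential growth of $yw$ give
\[
|W(\sigma)+e^{-2i\varphi(\zeta)}Z(\sigma)|\lesssim y(\zeta)w(\zeta).
\]
Hence $q/p_\zeta=1+O(w(\zeta))$, and this part of the integral is $O(w(\zeta))$.

For $|\sigma|\ge|\zeta|$ the same bound, with $\zeta$ and $\sigma$ exchanged, gives $q=-e^{-2i\varphi(\sigma)}+O(w(\sigma))$. The same holds for $p_\sigma$. Also $p_\zeta=-e^{-2i\varphi(\zeta)}+O(w(\zeta)/n)$, because $1/|P|\lesssim w/n$. So the product of the two brackets is
\[
2i\sin2\phi+O\big(w(\sigma)+w(\zeta)/n\big).
\]
Replacing $\Delta Z$ by $Z(\sigma)$ causes an error of the same size, since $|\phi|\,y(\zeta)/y(\sigma)\lesssim w(\sigma)$. So does replacing $\varphi(\sigma)$ by $\varphi(|\sigma|)$. By \eqref{growth}, \eqref{phi1} and \eqref{phi2}, this part of the integral equals $I-B+O(w(\zeta)\log n)$. Finally, $\gamma\alpha'$, $n\sin2\psi$ and $I(1+\cos2\psi)$ are all $O(w)$ for $|\zeta|\ge1$.
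\end{proof}

In the core we need more precision, but only on the circle $\zeta=Re^{i\vartheta}$. Note that $\ell\lesssim1+|\log|\sin\vartheta||$ there. By \eqref{Kg} we have $\Re x'\gtrsim1$ in $D$. Thus $|x_1\pm x|\approx|R\pm\zeta|$, and $x/x_1$ omits the real half-lines $(-\infty,-1]$ and $[1,\infty)$. So
\[
L=\tfrac12\log\big(1-x^2/x_1^2\big)
\]
is a symmetric function in the Hardy space $H^2(D)$, with $L(0)=0$ and $|\Im L|<\pi/2$.

\begin{proposition}\label{prop:circle}
(a) We have $\|A-1+\Sigma-L\|_{L^2(\partial D)}=o(1)$.

(b) On the quarter circle $0\le\vartheta\le\pi/2$ we have $H=h+\mu P+O(\eps\delta)$, where
\[
h=-im_0+\frac{m_1-m_2}{2i},\qquad\mu=-(m_1+m_2)-n-\frac{i\gamma n}\zeta .
\]
Moreover $\mu=\nu+O(\ell)$ and $\|h\|_{L^\infty}+\|h'\|_{L^1}\lesssim1/\eps$.
\end{proposition}

\begin{proof}
On the quarter circle, Lemma \ref{lem:m} and \eqref{S1} give
\[
m_1+m_2=-n-\nu+O(\ell),\qquad|m_0|+|m_1-m_2|\lesssim1/\eps .
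\]
We have $n\delta^2=\eps^2$ and $\eps^{-2}/n=\eps^2\delta$. So \eqref{KP} and Lemma \ref{lem:basic}(a) give
\begin{gather*}
\cos2\alpha=1+O(\delta^2\log^2n),\qquad\gamma\alpha'=\gamma nP/\zeta+O(\eps\delta),\\
n\sin2\alpha=2nP+O(\eps\delta),\qquad n\sin2\psi=2nP+O(\eps\delta).
\end{gather*}
Inserting this in \eqref{SO} yields the formulas for $H$ and $\mu$, and also
\begin{equation}\label{Sigmacircle}
\Sigma=\tfrac12(m_1+m_2)+o(1).
\end{equation}
The integrand of $m_j'$ is bounded by $C/d$ times \eqref{majorant}. Hence $|m_j'|\lesssim\ell/(n^{-1}+\Im\zeta)$, and $\|h'\|_{L^1}\lesssim\log^2n$. This proves (b).

For (a), fix $\vartheta_0>0$ and let $\vartheta_0\le\vartheta\le\pi/2$. Then $d\gtrsim\vartheta_0+y(\sigma)$. So the part $|\tau(\sigma)|\ge M$ of $m_j'$ is at most $C\vartheta_0^{-3}(e^{-M/3}+n^{-1})$. On the part $|\tau(\sigma)|\le M$ we use Lemma \ref{lem:basic}(b) and oddness. At $\zeta$ we use $Z,W=x+o(1)$ and $Z',W'=x'+o(1)$. Letting $n\to\infty$ and then $M\to\infty$, we obtain
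\[
m_1'=\sum_\pm\pm\frac{x'}2\int_0^{\infty e^{\mp1.3i}}\partial_zk(x_1\mp x,v)\,dv+o(1),\qquad k(z,v)=\frac{v(z+iv)}{(z-iv)^3}.
\]
The denominators stay away from zero by Lemma \ref{lem:arc}. By homogeneity $z\partial_zk=-\partial_v(vk)$, and $vk\to1$ as $v\to\infty$. So the integrals equal $-1/(x_1\mp x)$, and $m_1'=L'+o(1)$. The same computation with $k(z,v)=v(z-iv)/(z+iv)^3$ gives $m_2'=L'+o(1)$.

By \eqref{Sigmacircle}, $A-1+\Sigma-L$ differs by $o(1)$ on this arc from its value at $iR$, which is real and $O(1)$. On the whole circle it is $O(1+|\log|\sin\vartheta||)$. By symmetry it is within $o(1)$ of a constant in $L^2(\partial D)$. Its mean value is zero by \eqref{bdef}, so this constant is $o(1)$.
\end{proof}

\section{Construction of the profile}\label{sec:fix}

We define a map $(g,P,I,\nu)\mapsto(\tilde g,\tilde P,\tilde I,\tilde\nu)$ from $\cK$ into itself, and we show that its fixed points solve \eqref{system}. All the functions produced below are symmetric and holomorphic in $\cD$.

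\subsection{The stretching}
Define $\tilde g$ by $\tilde g(0)=0$ and
\begin{equation}\label{gnew}
\zeta\tilde g'=A-1+\Sigma-\frac{\zeta PP'}{1+P^2}.
\end{equation}
The right side vanishes at $0$ by \eqref{bdef}. In $D$ the last term is $o(1)$. Proposition \ref{prop:circle}(a) and the Cauchy--Schwarz inequality for the Taylor coefficients give
\[
\tilde g(\zeta)=\int_0^\zeta L(\sigma)\frac{d\sigma}\sigma+o(1)\qquad\text{in }D.
\]
The even function $\tanh(L/2)$ maps $D$ into the unit disc and vanishes at $0$. By the Schwarz lemma its modulus is at most $u=|\zeta/R|^2$. Hence $|L|\le2\operatorname{artanh}u$ and $|\Im L|\le2\arctan u\le2u$. Integrating against $du/(2u)$ we get
\[
|\tilde g|\le\pi^2/8+o(1)<2,\qquad|\Im\tilde g|\le1+o(1)<1.1\qquad\text{in }D .
\]

In all of $\cD$, \eqref{KP} and \eqref{mainest} give
\[
\zeta\tilde g'=\Big(\frac n2-S\Big)\cos2\psi+O(\eps^{-2}).
\]
For $|\zeta|\le1$ this is $O(\eps^{-2})$ by \eqref{S1}, and $r=1$ there. For $|\zeta|\ge1$ it gives
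\begin{equation}\label{gdiff}
\zeta\tilde g'-n(r-1)=\frac n2\Big(\frac{S(\zeta)}{S(1)}-\varsigma\Big)+O(\eps^{-2}).
\end{equation}
Use $1/\sigma\in(0,1]$ as the variable of integration in $S$, and put $s=1/|\zeta|$. Write $|\sigma Z'/(nZ)|=r+r_1$, so that $|r_1|\le1.02\eps+Cw$. In this variable $\int_0^sr^2=\varsigma/2$, $\int_0^1r^2=1/2$ and $\int_0^1w\lesssim1/n$. Hence
\[
\frac{S(\zeta)}{S(1)}-\varsigma=4(1-\varsigma)\int_0^srr_1-4\varsigma\int_s^1rr_1+O(\eps^2).
\]
Two applications of the Cauchy--Schwarz inequality give
\[
(1-\varsigma)\int_0^sr+\varsigma\int_s^1r\le\sqrt{\frac{\varsigma(1-\varsigma)}2}\Big(\sqrt{s(1-\varsigma)}+\sqrt{(1-s)\varsigma}\Big)\le\frac1{2\sqrt2}.
\]
So \eqref{gdiff} has modulus at most $(1.02/\sqrt2+o(1))n\eps$. Thus $\tilde g$ satisfies \eqref{Kg}.

\subsection{The bending of the arms}
Let $E=G+I\cos2\psi$, so that $|E|\lesssim w\log n$. Define $\tilde I$ by the linear equation
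\begin{equation}\label{Inew}
\zeta\tilde I'=2S_0\chi\,(\tilde I\cos2\psi-E),\qquad\tilde I(0)=0 .
\end{equation}
On each ray, $\frac2nS_0\chi\cos2\psi$ equals $-\varsigma\mathbf 1_{\{|P_0|\ge1\}}$ plus a function whose $L^1(d\tau)$ norm is $O(1)$. This follows from \eqref{basic}, \eqref{KP} and $\int_0^\infty\varsigma\,d\tau\lesssim n$. Also $\int_{|P_0|\le1}|\chi|\,d\tau\lesssim1$. Since $\partial_\tau\log w\ge-\varsigma/4$, variation of constants gives $|\tilde I|\lesssim w\log n$. Then \eqref{Inew} gives $|\zeta\tilde I'|\lesssim|S_0\chi|\,w\log n$. Thus $\tilde I$ satisfies \eqref{KI}.

\subsection{The resonance in the core}
We would like to solve $\zeta\tilde P'-n\tilde P=H$. The Taylor coefficients with index close to $n$ are resonant, so we determine them separately on the circle.

For real $\lambda$, let $Q$ solve
\[
(\zeta\partial_\zeta-n)Q=(\mu-\lambda)Q+H-\mu P,\qquad Q(R)=\delta,
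\]
on the quarter circle, where $\zeta\partial_\zeta=-i\partial_\vartheta$. Explicitly,
\[
Q=P_0e^\Phi(1+z),\qquad\Phi=i\int_0^\vartheta(\mu-\lambda),\qquad z=i\int_0^\vartheta e^{-\Phi}\,\frac{H-\mu P}{P_0}.
\]
Put $\mu_0=\frac2\pi\Re\int_0^{\pi/2}\mu=\nu+O(1)$, and let $|\lambda-\mu_0|\le1$. Then $\|\mu-\lambda\|_{L^2}\lesssim1$. We use Proposition \ref{prop:circle}(b) and integrate by parts in the term containing $h/P_0=\delta^{-1}he^{-in\vartheta}$. This gives
\[
|z|+|\partial_\lambda z|\lesssim\eps+\frac1{\eps n\delta}\lesssim\eps .
\]
So there is a unique $\lambda$ in this interval with $\lambda=\mu_0+\frac2\pi\arg(1+z)|_{\vartheta=\pi/2}$. We fix it, and we set
\[
\tilde\nu=\nu-\lambda=O(1).
\]
For this $\lambda$ the value $Q(iR)$ is real, since $n$ is even. So $Q$ extends to a symmetric Lipschitz function on $\partial D$, with $|Q|\lesssim\delta$. Extend $\mu$ symmetrically as well, and put
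\[
e=(\zeta\partial_\zeta-n)Q-H=(\mu-\lambda)Q-\mu P,\qquad\text{so that }\|e\|_{L^2(\partial D)}\lesssim\delta\log^2n .
\]

Let $N=\eps^{-3}$, and let $\Pi$ be the Fourier projection onto the powers $\zeta^j$ with $|j-n|\le N$. We regard $\Pi e$ as a polynomial. Define $\tilde P$ by
\begin{equation}\label{Pnew}
\zeta\tilde P'-n\tilde P=H+(1-\chi)\Pi e .
\end{equation}
The Taylor series of $\chi$ starts with $\zeta^{2n}$, so the right side has no $\zeta^n$ term. Hence \eqref{Pnew} has holomorphic solutions in $\cD$. We take the one whose coefficient of $\zeta^n$ equals that of $Q$. On the circle
\[
(\zeta\partial_\zeta-n)(\tilde P-Q)=-(1-\Pi)e-\chi\Pi e ,
\]
and $\Pi$ annihilates the right side. Therefore
\begin{equation}\label{PQ}
N\|\tilde P-Q\|_{L^2(\partial D)}+N^{1/2}\|\tilde P-Q\|_{L^\infty(\partial D)}\lesssim\|e\|_{L^2(\partial D)} .
\end{equation}
It follows that $|\tilde P|\lesssim\delta$ in $D$, and that $\tilde P(R)/P_0(R)=1+o(\eps)$.

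On $\overline D$ we have $|\Pi e|\lesssim N^{1/2}\delta\log^2n$. Since $\Pi e$ has degree at most $n+N$, outside $D$ we have $|\Pi e|\lesssim N^{1/2}|P_0|^{1+N/n}\log^2n$. So the right side of \eqref{Pnew} is $O(\eps^{-3/2}\log^2n)$ in $\cD$, which is at most $\eps^{-2}$. Finally we integrate $|(\tilde P/P_0)'|\le\eps^{-2}/|\zeta P_0|$ from $\pm R$. This shows that $\tilde P/P_0$ varies by $O(\eps^{-2}/(n\delta))=O(\eps^2)$ in $\cD\setminus D$. Thus $\tilde P$ satisfies \eqref{KP}.

\subsection{The fixed point}
The map is continuous. Indeed, consider a convergent sequence in $\cK$. By the bounds on the derivatives, $g,P,I$ converge uniformly on bounded subsets of $\overline\cD$, and $B$ converges. By Lemma \ref{lem:arc} and dominated convergence, $b$ converges and the $m_j$ converge uniformly on bounded sets. So $\Sigma$ and $H$ converge locally uniformly in $\cD$. On $\partial D$, $H$ converges weakly-$*$ and $\mu$ converges uniformly. Then $\lambda$, $Q$ and $\Pi e$ converge, and so do the solutions of \eqref{gnew}, \eqref{Inew} and \eqref{Pnew}.

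By the Schauder--Tychonoff theorem, a continuous map of a nonempty compact convex subset of a locally convex space into itself has a fixed point. At a fixed point $\lambda=0$, so $e=\mu(Q-P)$. Since $|\mu|\lesssim\log n\ll N$, \eqref{PQ} forces $Q=P$ and $e=0$. Then \eqref{Pnew} and \eqref{Inew} say that
\[
\zeta\psi'=\frac n2\sin2\psi+(1-\chi)G,\qquad\zeta\varphi'=\chi G .
\]
Their sum is $\zeta\alpha'=B+\Omega$. Equation \eqref{gnew} says that $\zeta\rho'=A-1+\Sigma$. So \eqref{system} holds, and $Y$ solves \eqref{profile}.

By Proposition \ref{prop:global}, $\zeta Z''/Z'=a-1+O(n/|\zeta|)$. Integrating twice, we get for fixed $n$
\begin{equation}\label{asym}
Z=c_1\zeta^a\big(1+O_n(|\zeta|^{-1})\big),\qquad Z'=ac_1\zeta^{a-1}\big(1+O_n(|\zeta|^{-1})\big)
\end{equation}
as $\Re\zeta\to+\infty$ in $\cS$, with $c_1\ne0$. Together with Lemma \ref{lem:arc}, this proves Theorem \ref{thm:profile} except for the inequality $B>0$.

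\section{Positivity of the rotation rate}\label{sec:B}

The number $B$ is exponentially small, and the estimates above do not detect its sign. We use the Wronskian $V=WZ'-ZW'$. On $\cS_+=\cS\cap\{|\zeta|\ge1,\ \Re\zeta>0\}$ put
\[
f=\frac{V}{2in\,\zeta^{2A-1}} .
\]
This function is real on the real axis. By Lemma \ref{lem:basic}(b), $f(1)\approx1$. By \eqref{asym}, $f$ is bounded and $f(+\infty)=|c_1|^2B/n$. So the next proposition completes the proof of Theorem \ref{thm:profile}.

\begin{proposition}
We have $f(\zeta)\approx1$ for all real $\zeta\ge1$.
\end{proposition}

\begin{proof}
Let $\zeta\in\cS_+$ with $\Im\zeta\ge0$. In \eqref{U} we combine $\sigma$ with $-\sigma$. We then move the half-line to the contour $\cC_+$, which goes vertically from $0$ to $\cC$ and then follows $\cC$ to the right. This gives $U=F(Z,W)-i\gamma Z'$, where
\begin{gather*}
F(z_1,z_2)=\frac b{4n}\int_{\cC_+}\big(k_\sigma(z_1,z_2)-k_\sigma(-z_1,-z_2)\big)d\sigma,\\
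k_\sigma(z_1,z_2)=\frac{Z'(\sigma)^2}{Z(\sigma)-z_1}+\frac{W'(\sigma)^2(Z(\sigma)-z_1)}{(W(\sigma)-z_2)^2}.
\end{gather*}
Define $F^*$ by exchanging $(Z,z_1)$ with $(W,z_2)$. The profile equation reads
\[
(\zeta+i\gamma)Z'=aZ+F(Z,W),\qquad(\zeta+i\gamma)W'=\bar aW+F^*(Z,W).
\]
Incompressibility is the identity $\partial_1F+\partial_2F^*=0$. Differentiating these equations, and using $(aZ+F)W'=(\bar aW+F^*)Z'$, we find
\begin{equation}\label{wronsk}
(\zeta+i\gamma)V'=(2A-1)V+W'\,\mathsf EF-Z'\,\mathsf EF^*,\qquad\mathsf E=z_1\partial_1+z_2\partial_2-1 .
\end{equation}

Write the last two terms as $\int_{\cC_+}\mathsf k\,d\sigma$. The kernel $\mathsf k$ is a rational function of the values of $Z,W,Z',W'$ at $\zeta$ and $\sigma$, and Lemma \ref{lem:arc} controls its denominators. The integrand of $F$ is odd in $(z_1,z_2)$, and $\mathsf E$ annihilates linear functions. Hence
\begin{equation}\label{kbound}
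|\mathsf k|\lesssim\frac{|Z'(\zeta)||Z'(\sigma)|^2}n\,\frac{y(\zeta)^3}{(y(\zeta)+y(\sigma))^4}.
\end{equation}
In particular the part $|\sigma|\le1$ of the integral is $O(n/|\zeta|)$.

For $|\sigma|\ge1$ we gain a further factor. The kernel vanishes when the four ratios $W/Z$ and $W'/Z'$, taken at $\zeta$ and at $\sigma$, are equal. The bound \eqref{kbound} persists when these ratios are changed by a small absolute constant. By the Cauchy estimates we may therefore multiply \eqref{kbound} by the diameter of the set of the four ratios. Now
\[
\Big|\frac{W'}{Z'}-\frac WZ\Big|+\Big|\partial_\tau\frac WZ\Big|\lesssim\beta:=\frac{|f||\zeta|^{2A}}{y^2}.
\]
So with $l=|\tau(\sigma)-\tau(\zeta)|$ the diameter is $\lesssim(1+l)\sup\beta(\sigma')$, where $\sigma'\in\cS_+$ has modulus between $|\zeta|$ and $|\sigma|$. The function $|\zeta|^{2A}$ grows in $\tau$ at the rate $1+o(1)$, and $y^2$ at a rate at least $1-o(1)$. For either ordering of $|\zeta|$ and $|\sigma|$ this gives
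\[
\frac{y(\zeta)^4y(\sigma)^2}{(y(\zeta)+y(\sigma))^4}\,\beta(\sigma')\lesssim|\zeta|^{2A}e^{-0.9l}|f(\sigma')| .
\]
Put
\[
M(\zeta)=\sup_{\sigma\in\cS_+}e^{-|\tau(\sigma)-\tau(\zeta)|/2}|f(\sigma)|<\infty .
\]
We obtain $|\mathsf k||d\sigma|\lesssim n|\zeta|^{2A-2}e^{-l/3}M(\zeta)\,d\tau(\sigma)$. Since $M(\zeta)\gtrsim|\zeta|^{-n/2}$, the part $|\sigma|\le1$ is also $O(n|\zeta|^{2A-2}M)$. As $\gamma A\lesssim1$, \eqref{wronsk} yields
\begin{equation}\label{fprime}
|f'(\zeta)|\lesssim|\zeta|^{-2}M(\zeta).
\end{equation}
By reflection this holds in all of $\cS_+$.

We have $M(\sigma)\le e^{l/2}M(\zeta)$. Integrating \eqref{fprime} therefore gives
\[
|f(\sigma)|\le|f(\zeta)|+Cn^{-1}e^{l/2}M(\zeta),
\]
and so $M(\zeta)\le2|f(\zeta)|$. Then \eqref{fprime} says that $|f'/f|\lesssim|\zeta|^{-2}$, which proves the proposition.
\end{proof}

\section{Linear estimates around the profile}\label{sec:lin}

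We now fix one profile, with $A\ge4$. From here on constants may depend on it and on $\TE$, and the auxiliary notation of \S\ref{sec:class}--\S\ref{sec:B} is no longer in force. Put $\varrho=\varrho(\theta)=|t|+|\theta|$.

We first close up the self-similar solution \eqref{ansatz}. Let $\upsilon$ be a smooth cutoff that equals $1$ for $|\theta|\le1$ and is supported in $|\theta|<2$. Complete the arc $c\operatorname{sgn}(\theta)|\theta|^a$, $|\theta|\le2$, outside the disc of radius $|c|2^A$, to a Jordan curve $\Gamma:\T\to\C$ that is smooth with $\Gamma'\ne0$ for $\theta\ne0$. Set
\[
X_\circ=\upsilon X_*+(1-\upsilon)\Gamma .
\]
By Theorem \ref{thm:profile} and the Cauchy estimates, the curve $X=X_*$ on $\R$ satisfies
\begin{equation}\label{ref}
\begin{gathered}
|\Delta X|\approx|\eta-\theta|\,(\varrho(\theta)+\varrho(\eta))^{A-1},\\
|X''|+|\partial_tX'|\lesssim\varrho^{A-2},\qquad|X'''|\lesssim\varrho^{A-3}.
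\end{gathered}
\end{equation}
So does $X=X_\circ$ on $\T$ when $|t|$ is small. On $\T$ we always take $|\eta-\theta|\le\pi$.

Next we derive the equation for $\log X'$. Let $\cU^e$ denote \eqref{peskin} with the factor $\TE(|X'|)/|X'|$ replaced by a real function $1+e(\eta)$. Put
\[
u=\frac{(\eta-\theta)X'(\eta)}{\Delta X},\qquad v=\frac{(\eta-\theta)X'(\theta)}{\Delta X},\qquad k(u,v)=u^2-\bar u^2+2\bar u^2\frac{\bar v}v-2\bar u\bar v .
\]
For smooth data, $\partial_\theta\cU^e[X]/X'$ is the Hadamard finite part of $\frac1{8\pi}\int(1+e(\eta))(k+2\bar u\bar v)(\eta-\theta)^{-2}d\eta$. The finite part of $\int\bar u\bar v(\eta-\theta)^{-2}d\eta$ vanishes, because the integrand is a derivative in $\eta$. Hence
\begin{gather}
\frac{\partial_\theta\cU^e[X]}{X'}=(1+e)\cG[X]+\frac1{8\pi}\pv\int\frac{(e(\eta)-e(\theta))(k+2\bar u\bar v)}{(\eta-\theta)^2}\,d\eta,\label{logeq}\\
\cG[X]=\frac1{8\pi}\pv\int\frac{k(u,v)}{(\eta-\theta)^2}\,d\eta .\notag
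\end{gather}
Near $u=v=1$ we have
\begin{equation}\label{cancel}
k(u,v)=2\log(u/v)+O(|u-1|^2+|v-1|^2).
\end{equation}
This is a form of the cancellation used in \cite{CS}. It shows that $\cG[X]$ equals $-\frac14\Lambda\log X'$ locally, up to an absolutely convergent integral. By approximation, \eqref{logeq} holds in the sense of distributions when $X',e\in C^{3/4}$ and $|X|_*>0$.

For $\beta\in\{0,\frac14\}$ we use, at each time $t<0$, the quantities
\[
[p]_\beta=\sup_{\eta\ne\theta}\frac{|p(\eta)-p(\theta)|}{|\eta-\theta|^{3/4}}\,(\varrho(\theta)+\varrho(\eta))^{3/4-\beta},\qquad|f|_\beta=\sup_\theta\varrho^{1-\beta}|f| .
\]

\begin{lemma}\label{lem:expand}
Let $X$ be a closed curve with $X'=X_\circ'e^p$, where $\|p\|_{L^\infty}$ is small. Then
\[
\cG[X]=\cG[X_\circ]-\tfrac14\Lambda p+K_\circ p+\cN(p),
\]
where $K_\circ$ is real linear, $\cN(0)=0$, and
\[
|K_\circ p|_\beta\lesssim[p]_\beta,\qquad|\cN(p)-\cN(q)|_\beta\lesssim([p]_0+[q]_0)\,[p-q]_\beta .
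\]
The corresponding linear operator $K_*$ for $X_*$ on $\R$ satisfies the same bound.
\end{lemma}

\begin{proof}
We have $u=u_\circ e^{p(\eta)}/m$ and $v=v_\circ e^{p(\theta)}/m$, where $m=(\Delta X_\circ)^{-1}\int_\theta^\eta X_\circ'e^p$. With $h=|\eta-\theta|$, \eqref{ref} gives
\[
\int_{[\theta,\eta]}|X_\circ'|\lesssim|\Delta X_\circ|,\qquad|u_\circ-1|+|v_\circ-1|\lesssim\min(1,h/\varrho).
\]
So $k(u,v)-k(u_\circ,v_\circ)-2(p(\eta)-p(\theta))$ is a smooth function of $p-p(\theta)\in C([\theta,\eta])$ near $0$, with uniformly bounded second derivative. By \eqref{cancel}, its first derivative at $0$ is $O(\min(1,h/\varrho))$. The oscillation of $p$ on $[\theta,\eta]$ is $\lesssim[p]_\beta\,h^{3/4}(\varrho+h)^{\beta-3/4}$. Both bounds now follow from
\[
\int_0^\infty h^{3/2}(\varrho+h)^{\beta-3/2}\frac{dh}{h^2}\lesssim\varrho^{\beta-1}.
\]
On $\T$, the part $h>\pi$ of the integral that defines $\Lambda p$ is included in $K_\circ$.
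\end{proof}

For $0<\kappa<\frac14$ and functions on the time interval $[-T,0)$, define
\begin{gather*}
\|f\|_{\mathcal F}=\sup_t|t|^{1/4-\kappa}|f|_{1/4},\\
\|p\|_{\mathcal X}=\sup_t\Big(|t|^{1/4-\kappa}[p]_{1/4}+T^{-\kappa}\big([p]_0+\|p\|_{L^\infty}\big)\Big).
\end{gather*}

\begin{proposition}\label{prop:lin}
There is $\kappa\in(0,\frac14)$ with the following property. For every $T>0$ there is a real linear map $f\mapsto p$ such that $p$ is a mild solution of
\[
\partial_tp+\tfrac14\Lambda p=K_*p+f\qquad\text{on }[-T,0)\times\R ,
\]
and $\|p\|_{\mathcal X}\le C\|f\|_{\mathcal F}$ with $C$ independent of $T$.
\end{proposition}

\begin{proof}
By scaling we take $T=1$. Let $\cB_\beta$ be the Banach space of functions modulo constants with the norm $[\cdot]_\beta$ at $t=-1$. Translation by $h$ has norm $\lesssim(1+|h|)^{3/4}$ on $\cB_\beta$. So the Poisson semigroup $e^{-s\Lambda}$ is bounded on $\cB_\beta$ for $0\le s\le1$. For these $s$ the Poisson kernel also gives
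\[
|e^{-s\Lambda}f|+s|\partial_\theta e^{-s\Lambda}f|\lesssim(1+|\theta|)^{-3/4}|f|_{1/4},
\]
and hence
\[
[e^{-s\Lambda}f]_0+\|e^{-s\Lambda}f\|_{C^{7/8}}\lesssim s^{-7/8}|f|_{1/4}.
\]
By Lemma \ref{lem:expand} and Picard iteration, the equation is well posed in $\cB_{1/4}$ for $-1\le t\le-\frac12$. The Duhamel term is bounded in $\cB_0\cap C^{7/8}$, and this space embeds compactly in $\cB_{1/4}$.

Let $p_j(\xi)=p(-2^{-j},2^{-j}\xi)$. By scale invariance,
\[
p_{j+1}=\mathsf Sp_j+d_j,\qquad\mathsf S=\mathsf S_0+\mathsf C,\qquad[d_j]_0\lesssim2^{-\kappa j}\|f\|_{\mathcal F}.
\]
Here $\mathsf C$ is compact on $\cB_{1/4}$ and bounded from $\cB_{1/4}$ to $\cB_0$. The free part satisfies
\[
\mathsf S_0^jp=\big(e^{-(1-2^{-j})\Lambda/4}p\big)(2^{-j}\,\cdot\,),\qquad\|\mathsf S_0^j\|_{\cB_\beta\to\cB_\beta}\lesssim2^{-\beta j}.
\]
So the complexification of $\mathsf S$ on $\cB_{1/4}$ has essential spectral radius at most $2^{-1/4}$. Choose $\kappa\in(0,\frac14)$ so that there is no spectrum on the circle $|z|=2^{-\kappa}$. Let $\Pi_u$ be the spectral projection for $|z|>2^{-\kappa}$. It is real and has finite rank.

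We claim that $\Pi_u\cB_0$ is the whole range of $\Pi_u$. If $q$ is in this range, then $\mathsf S_0^j\mathsf S^{-j}q\to0$, while
\[
q-\mathsf S_0^j\mathsf S^{-j}q=(\mathsf S^j-\mathsf S_0^j)\mathsf S^{-j}q\in\cB_0 .
\]
So $\Pi_u\cB_0$ is dense in a finite dimensional space, which proves the claim.

We can therefore choose $p_0\in\cB_0$, linearly and boundedly in $f$, with
\[
\Pi_up_0=-\sum_{j\ge0}\mathsf S^{-j-1}\Pi_ud_j .
\]
Let $\|f\|_{\mathcal F}=1$. Summing geometric series in the two spectral subspaces gives $[p_j]_{1/4}\lesssim2^{-\kappa j}$. Then $p_{j+1}-\mathsf S_0p_j$ is $O(2^{-\kappa j})$ in $\cB_0$, and so $[p_j]_0\lesssim1$. The estimate on one time step extends these bounds to the intermediate times. Finally we take the representative with $p_0(0)=0$, which is bounded. Since $|K_*p+f|\lesssim|t|^{\kappa-1}$, Duhamel's formula gives $\|p\|_{L^\infty}\lesssim1$.
\end{proof}

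\section{Proof of the main theorem}\label{sec:proof}

We use two standard facts, both proved by Littlewood--Paley decomposition as in \cite[Chapter 2]{BCD}. First, multiplication is bounded from $C^{3/4}\times C^{-1/4}$ to $C^{-1/4}$. Second, on time intervals of length at most one, the solution of $\partial_tp+\frac14\Lambda p=h$ with zero data is $C^{3/4}$ in $(t,\theta)$, with norm $\lesssim\sup_t\|h\|_{C^{-1/4}}$. We also use the following result.

\begin{theorem}[{\cite[Theorems 1.5 and 1.6]{CS}}]\label{thm:CS}
Let $\TE$ be smooth on $(0,\infty)$ with $\TE>0$ and $\TE'>0$. Let $X_0'\in\dot B^{1/2}_{2,1}(\T)$ and $|X_0|_*>0$. Then for a short time the Peskin problem has a unique weak solution with data $X_0$, in the class where $X'$ and $\TE(|X'|)X'/|X'|$ lie in $L^2_t(L^\infty\cap\dot H^{1/2})$ and $\inf_t|X(t)|_*>0$. It is smooth for positive times. The existence time is uniform for data that are bounded in $C^{1,3/4}$ and have $|X_0|_*$ bounded below.
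\end{theorem}

\subsection{The equation for the perturbation}
Let $T$ be small, and put $\lambda=T$. We look for a solution of the form $\lambda X$. Then $X$ has to solve $\partial_tX=\cU^e[X]$ with
\[
e=\frac{\TE(\lambda|X'|)}{\lambda|X'|}-1 .
\]
For Hooke's law $e=0$. Fix a smooth $\omega$ supported in $|\theta|>2$ with $\int\omega\Gamma'\ne0$. We set
\[
X'=X_\circ'e^{\hat p},\qquad\hat p=p+\mathsf c\,\omega ,
\]
where $\mathsf c=\mathsf c(t,p)\in\C$ is determined by $\int_\T X'=0$. By the implicit function theorem, $\mathsf c$ is a Lipschitz function of small $p\in L^\infty$ that vanishes at $p=0$, uniformly in $t$. We will solve
\begin{equation}\label{peq}
\partial_tp=\frac{\partial_\theta\cU^e[X]}{X'}-\frac{\partial_tX_\circ'}{X_\circ'} .
\end{equation}
By \eqref{logeq} and Lemma \ref{lem:expand}, this is
\begin{equation}\label{peq2}
\partial_tp+\tfrac14\Lambda p-K_\circ p=\mathcal R+(K_\circ-\tfrac14\Lambda)(\mathsf c\,\omega)+\cN(\hat p)+\cE(\hat p).
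\end{equation}
Here $\mathcal R=\cG[X_\circ]-\partial_tX_\circ'/X_\circ'$, and $\cE$ collects the terms of \eqref{logeq} that contain $e$.

The function $\mathcal R$ is bounded. For $|\theta|\ge\frac12$ this follows from \eqref{ref}. For $|\theta|\le\frac12$ we have $\mathcal R=\cG[X_\circ]-\cG[X_*]$, and the two integrands agree for $|\eta|\le1$.

We claim that $\cE$ maps a small ball for the norm $[\cdot]_0+\|\cdot\|_{L^\infty}$ into $C^{-1/4}$, with size and Lipschitz constant $O(\lambda)$. Let $\varrho_1=t^2+\sin^2(\theta/2)\approx\varrho^2$. Since $\TE(r)/r$ is smooth and $A\ge4$, we have $\|e/\varrho_1\|_{C^{3/4}}\lesssim\lambda$. The function $\varrho_1\hat p$ is bounded in $C^{3/4}$, and the commutator $[\Lambda,\varrho_1]\hat p$ is bounded in $L^\infty$. Also $|\cG[X_\circ]|\lesssim1/\varrho$. By Lemma \ref{lem:expand} with $\beta=0$, $\varrho_1\cG[X]$ is therefore bounded in $C^{-1/4}$. The product estimate now controls $e\,\cG[X]$. For the integral in \eqref{logeq} we use, with $h=|\eta-\theta|$,
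\[
|e(\eta)-e(\theta)|\lesssim\lambda h^{3/4}(\varrho+h),\qquad|k+2\bar u\bar v-2|\lesssim\Big(\frac h{\varrho+h}\Big)^{3/4}.
\]
So this integral equals $-\frac14\Lambda e$ plus a function of size $O(\lambda)$. The same bounds apply to differences, which proves the claim.

\subsection{The contraction}
Consider pairs $(f,g)$ on $[-T,0)\times\T$ in the unit ball of the norm
\[
\|f\|_{\mathcal F}+T^{-\kappa}\sup_t\|g\|_{C^{-1/4}} .
\]
Restrict $f$ to $[-\pi,\pi]$, extend it by zero, and let $p_1$ be given by Proposition \ref{prop:lin}. Let $p_2$ solve
\[
\partial_tp_2+\tfrac14\Lambda p_2=(1-\upsilon)f+g\quad\text{on }\T,\qquad p_2(-T)=0 .
\]
Since $|(1-\upsilon)f|\lesssim|t|^{\kappa-1/4}$, we have $\sup_t\|p_2\|_{C^{3/4}}\lesssim T^\kappa$. Put $p=\upsilon p_1+p_2$, regarded as a function on $\T$. Then $\|p\|_{\mathcal X}\lesssim1$, and
\begin{gather*}
\partial_tp+\tfrac14\Lambda p-K_\circ p=f+g+\mathcal L,\\
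\mathcal L=\tfrac14\big(\Lambda(\upsilon p_1)-\upsilon\Lambda p_1\big)+\big(\upsilon K_*p_1-K_\circ(\upsilon p_1)\big)-K_\circ p_2 .
\end{gather*}
The first two terms of $\mathcal L$ are pointwise $\lesssim[p_1]_0+\|p_1\|_{L^\infty}\lesssim T^\kappa$. For $|\theta|\ge\frac12$ this holds because $\varrho\approx1$. For $|\theta|\le\frac12$ it holds because the integrands cancel for $|\eta|\le1$. Also $|K_\circ p_2|_{1/4}\lesssim T^\kappa$. Hence $\|\mathcal L\|_{\mathcal F}\lesssim T^{1/4}$.

Equation \eqref{peq2} holds if
\[
f=\mathcal R-\mathcal L+(K_\circ-\tfrac14\Lambda)(\mathsf c\,\omega)+\cN(\hat p),\qquad g=\cE(\hat p).
\]
The maps $(f,g)\mapsto p$ and $(f,g)\mapsto\mathcal L$ are linear, and $|\mathsf c|+[\hat p]_0+\|\hat p\|_{L^\infty}\lesssim T^\kappa$. So on the unit ball the right sides have norm and Lipschitz constant
\[
O\big(T^{1/4-\kappa}+T^\kappa+\lambda T^{-\kappa}\big).
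\]
For small $T$ the contraction principle gives a solution $p$ of \eqref{peq}.

\subsection{Conclusion}
Locally in time, $p$ is bounded in $C^{3/4}$ and $\partial_tp$ is bounded in $C^{-1/4}$. So the chain rule is justified by mollification in $\theta$, and \eqref{peq} gives
\[
\partial_t(X_\circ'e^p)=e^{-\mathsf c\omega}\partial_\theta\cU^e[X].
\]
Differentiating the constraint $\int e^{\mathsf c\omega}X_\circ'e^p=0$ in time, we find $\dot{\mathsf c}\int\omega X'=0$. Hence $\mathsf c$ is constant and $\partial_tX'=\partial_\theta\cU^e[X]$. The velocity depends only on $X'$. So we may fix the translation by setting $X(t)=X(-T)+\int_{-T}^t\cU^e[X]$.

Since $\hat p$ is small in $L^\infty$, we have $|\Delta X|\approx|\Delta X_\circ|$. Thus $\lambda X$ is a weak solution in the class of Theorem \ref{thm:CS} on compact subintervals of $[-T,0)$. By that theorem it is smooth for $-T<t<0$. We rename $\lambda X$ as $X$ and $T/2$ as $T$. This gives a solution with smooth embedded initial data, and it remains to check (1)--(3).

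The forcing terms $K_*p_1+f$ and $(1-\upsilon)f$ are $O(|t|^{\kappa-1})$. By the derivative bounds for the Poisson kernel, their Duhamel integrals are continuous up to $t=0$, and they differ from their values at $(0,0)$ by
\[
O\Big(\int_0^1s^{\kappa-1}\min(1,\varrho/s)\,ds\Big)=O(\varrho^\kappa).
\]
The contributions of $g$ and of the initial value of $p_1$ are $C^{3/4}$ in $(t,\theta)$. Hence $p$ is continuous up to $t=0$, and $p=p(0,0)+O(\varrho^\kappa)$. This gives (1) with $\lambda_0=\lambda e^{p(0,0)}$.

The arc-chord estimate in (2) follows from \eqref{ref}. The $C^{1,3/4}$ bound follows from \eqref{ref} and the bound on $[\hat p]_0$. Since $B\ne0$, the function $\arg Y'$ is not constant. By (1), the tangent of $X(t)$ therefore turns by an angle $\gtrsim1$ along an arc of length $\approx|t|^A$. This gives the lower bound on the curvature.

Finally, $X'(t)$ converges uniformly as $t\to0$, and the velocity at $\theta=\pi$ stays bounded. So $X(t)$ converges in $C^1$. The limit is injective by \eqref{ref}. Letting $t\to0$ in (1) and integrating in $\theta$ gives (3). This completes the proof of Theorem \ref{thm:main}. \qed

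\end{document}
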